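\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\vN}{vN}
\DeclareMathOperator{\ITPFI}{ITPFI}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\F{{\mathbb F}}
\def\U{{\mathcal U}}

\begin{document}

\title{Essential countability and property (T) factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Combining local rigidity with a Baire category argument, we prove that
$\II_1$ factors with property (T) are classifiable by countable
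structures, and we find the exact complexity of the classification:
their isomorphism relation is Borel, and it is Borel bireducible with
isomorphism of finitely generated groups. The method also shows that
the rigid free ergodic actions of a Kazhdan group are classifiable up
to orbit equivalence by countable structures.
\end{abstract}

\section{Introduction}

Sasyk and T\"ornquist \cite{ST09a,ST09b,ST10} began the study of which
classes of von Neumann factors can be classified, and by what kind of
invariants. This paper settles the question for $\II_1$ factors with
property (T). The factors to be classified always have separable
predual.

Classification problems are compared by \emph{Borel reducibility}. For
equivalence relations $E,E'$ on standard Borel spaces $X,X'$, one writes
$E\leq_B E'$ if some Borel map $f:X\to X'$ satisfies
$$
x\,E\,y\iff f(x)\,E'\,f(y)\qquad (x,y\in X).
$$
The relation $E$ is \emph{classifiable by countable structures} if it
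reduces to isomorphism of the countable models of a countable language.
It is \emph{essentially countable} if it reduces to a Borel equivalence
relation with countable classes. Among the latter there is a universal
one, $E_\infty$, given by the shift action of the free group $\F_2$ on
$2^{\F_2}$ \cite{DJK}. Thomas and Velickovic \cite{TV} showed that
$E_\infty$ is bireducible with isomorphism of finitely generated groups.
So essential countability is a strong form of classifiability by
countable structures.

For factors, the results have mostly been negative. Factors of types II
and III are not classifiable by countable structures, and isomorphism of
$\II_1$ factors is not Borel \cite{ST09a}. Classification by countable
structures fails already for the Araki-Woods factors of the form
$\ITPFI_2$ \cite{ST10}, and it fails for free Araki-Woods factors
\cite{STV}.

The $\II_1$ factors with property (T) of Connes and Jones \cite{CJ} form
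a large class. It contains the factors of all icc Kazhdan groups, and
every $\II_1$ factor embeds into one of its members \cite{CDI}. Property
(T) has been a source of countability theorems ever since Connes
\cite{Co} used it to show that certain outer automorphism groups are
countable. Popa's separability arguments \cite{Po86} (see also
\cite{Oz} and \cite[\S4]{Po07}) show that $\Gamma\mapsto L\Gamma$ is
countable-to-one on icc Kazhdan groups, and Nicoara, Popa and Sasyk
\cite{NPS} obtained a similar result for twisted group factors. Such
theorems start from a family which is already parametrized by countable
objects. An arbitrary property (T) factor comes with no such parameter.
We show that one can always be extracted from the factor.

\begin{theorem}\label{main}
The isomorphism relation for $\II_1$ factors with property {\rm(T)} is
Borel, and it is Borel bireducible with $E_\infty$. In particular, there
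is a Borel assignment $M\mapsto\Gamma_M$ of finitely generated groups to
property {\rm(T)} factors such that
$$
M\simeq N\iff\Gamma_M\simeq\Gamma_N .
$$
The complexity $E_\infty$ is attained already by the twisted group
factors of a single Kazhdan group.
\end{theorem}

To our knowledge, it was not known whether this relation is Borel,
whether it is classifiable by countable structures, or whether it lies
above $E_\infty$. Together with \cite{ST10}, the theorem shows that the
property (T) factors admit a kind of classification that is impossible
even for infinite tensor products of $2\times2$ matrices.

The proof of the upper bound also applies to factors with a
distinguished Cartan subalgebra, and this gives:

\begin{theorem}\label{oe}
Let $H$ be a countable group. The free ergodic probability measure
preserving actions of $H$ whose crossed product has property {\rm(T)}
form a Borel set, on which orbit equivalence is Borel and essentially
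countable.
\end{theorem}

For a Kazhdan group these are the actions that are rigid in the sense of
Popa \cite{Po06a}, such as $SL_3(\Z)\curvearrowright\T^3$. Rigidity
cannot be dropped: by the theorem of Epstein, Ioana, Kechris and Tsankov
\cite{IKT}, the free ergodic actions of a non-amenable group are never
classifiable up to orbit equivalence by countable structures.

\section{A countability lemma}

This section contains the descriptive set theory that we need. Let $E$
be an equivalence relation on a standard Borel space $X$, and let $Z$ be
a Polish space. Suppose that for each $x\in X$ we are given
\begin{itemize}
\item a Polish space $Y_x$, with a dense sequence $(a^x_k)_{k\in\N}$;
\item a continuous map $L_x:Y_x\to Z$;
\item for each $j$ in a fixed countable set, a continuous pseudometric
$d^x_j$ on $Y_x$ and a closed set $R^x_j\subseteq Y_x$.
\end{itemize}
We omit $x$ from the notation when it is fixed. In the application,
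$Y_x$ is a space of generating sequences of a factor, $L_x$ records
their moments, and $d_j$ measures distance up to unitary conjugacy.

\begin{lemma}\label{count}
Assume the following.
\begin{enumerate}[\rm(A)]
\item The maps $x\mapsto L_x(a^x_k)$ and $x\mapsto d^x_j(a^x_k,a^x_l)$
and the sets $\{x:a^x_k\in R^x_j\}$ are Borel.
\item If $x\,E\,y$, then some homeomorphism $Y_x\to Y_y$ carries $L_x$
and all $d^x_j,R^x_j$ to $L_y,d^y_j,R^y_j$. If
$L_x(Y_x)\cap L_y(Y_y)\neq\emptyset$, then $x\,E\,y$.
\item For every $x$ there are $j$ and $a\in Y_x$ such that
$\{b:d_j(a,b)\leq\frac12\}\subseteq R_j$.
\item Whenever $a\in R^x_j$ and $b^m\in Y_x$ satisfy $d_j(a,b^m)\leq3$
and $L(b^m)\to L(a)$, the point $a$ is a cluster point of a sequence
$\tilde b^m\in Y_x$ with $L(\tilde b^m)=L(b^m)$ and
$d_j(\tilde b^m,b^m)=0$.
\end{enumerate}
Then $E$ is Borel and essentially countable.
\end{lemma}

\begin{proof}
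Fix a countable basis of $Z$. Given $x$, an index $j$ and a basic open
set $U$, put $W=L^{-1}(U)$. A \emph{$(j,U)$-plaque} of $x$ is a nonempty
set $\Omega\subseteq W\cap R_j$ which has $d_j$-diameter at most $1$ and
contains every $b\in W$ with $d_j(b,\Omega)<2$. In that case
\begin{equation}\label{ball}
\Omega=\{b\in W:d_j(a,b)<2\}\qquad\text{for every }a\in\Omega .
\end{equation}
So plaques are open, and distinct $(j,U)$-plaques are disjoint. Hence
$x$ has only countably many plaques.

\emph{Every $x$ has a plaque.} Take $j$ and $a$ as in (C). There is a
basic neighbourhood $U$ of $L(a)$ such that
$$
L(b)\in U\text{ and }d_j(a,b)\leq3\implies d_j(a,b)\leq\tfrac12 .
$$
Otherwise we could find $b^m$ with $\frac12<d_j(a,b^m)\leq3$ and
$L(b^m)\to L(a)$. The points $\tilde b^m$ given by (D) would cluster at
$a$ while $d_j(a,\tilde b^m)>\frac12$, which is impossible. For this
$U$, the set $\{b\in W:d_j(a,b)\leq\frac12\}$ is a plaque.

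\emph{If $\Omega$ is a plaque, then $L(\Omega)$ is a $G_\delta$ set.}
Let $O\subseteq\Omega$ be open and $a\in O$. If $b^m\in\Omega$ and
$L(b^m)\to L(a)$, then (D) gives an $m$ with $\tilde b^m\in O$, and so
$L(b^m)\in L(O)$. It follows that $L(O)$ is open in $L(\Omega)$. Thus
$L(\Omega)$ is a continuous open image of the Polish space $\Omega$. By
Sierpi\'nski's theorem \cite[8.19]{Ke} it is Polish, hence $G_\delta$ in
$Z$.

Now define
$$
\mathcal C_x=\{\overline{L_x(\Omega)}:\Omega\text{ is a plaque of }x\}.
$$
This is a nonempty countable subset of the Effros Borel space
$\mathcal F(Z)$ of closed subsets of $Z$. If $x\,E\,y$, then
$\mathcal C_x=\mathcal C_y$ by (B). Conversely, suppose that plaques
$\Omega$ of $x$ and $\Omega'$ of $y$ give the same closed set. Then
$L_x(\Omega)$ and $L_y(\Omega')$ are dense $G_\delta$ subsets of it, so
they meet, and $x\,E\,y$ by (B).

It remains to enumerate $\mathcal C_x$ in a Borel way. By \eqref{ball},
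every plaque has the form $\Omega=\{b\in W:d_j(a_k,b)<2\}$ for a triple
$(j,U,k)$ with $a_k\in W$. Such a set is a plaque if and only if
\begin{enumerate}[(i)]
\item $\Omega\subseteq R_j$;
\item $d_j(b,b')\leq1$ for all $b,b'\in\Omega$;
\item $d_j(a_k,b)\leq1$ whenever $b\in W$, $b'\in\Omega$ and
$d_j(b,b')<2$.
\end{enumerate}
Each of these says that an open subset of $Y_x$ or $Y_x^2$ is contained
in a closed one, so it can be tested on the points $a_l$. By (A), the
set of $x$ for which $(j,U,k)$ defines a plaque is therefore Borel.
Moreover, $\overline{L(\Omega)}$ meets an open set $V$ exactly when
$L(a_l)\in V$ for some $a_l\in\Omega$. So there are Borel maps
$h_n:X\to\mathcal F(Z)$ with $\mathcal C_x=\{h_n(x):n\in\N\}$.

We have $x\,E\,y\iff(\exists n)\ h_1(x)=h_n(y)$, so $E$ is Borel.
Finally, a Borel equivalence relation is essentially countable if there
is a Borel map under which the images of its classes are countable and
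pairwise disjoint \cite[Lemma 7.6.1]{Ka}. The map $h_1$ has this
property.
\end{proof}

\begin{remark}
Plaques are modelled on Hjorth's local orbits \cite{Hj}: a plaque
consists of the points that can be reached from one of its members by
short $d_j$-steps without leaving $L^{-1}(U)$. In a turbulent action
with meagre orbits, local orbits are meagre in their closures. Here the
image of a plaque is comeagre in its closure, so the closure remembers
the equivalence class. For other criteria for essential countability,
concerning discrete and locally compact structures, see \cite{HK} and
\cite{HMT}.
\end{remark}

\section{Proof of the main theorem}

The proof has two parts. First we use property (T) to check the
hypotheses of Lemma \ref{count} for generating sequences of unitaries,
which gives the upper bound. Then we construct a Kazhdan group $\Gamma$
and a family of $2$-cocycles on it, indexed by $2^{\F_2}$, whose twisted
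group factors are isomorphic exactly when the indices lie in the same
orbit.

\subsection*{The upper bound}

Let $\vN(\mathcal H)$ be the Effros Borel space of von Neumann algebras
on a separable infinite dimensional Hilbert space \cite{Ef}. The $\II_1$
factors form a Borel subset of it \cite{Ni}. By the selection theorem in
\cite{Ef} and functional calculus, there are Borel maps $M\mapsto u^M_i$
such that $(u^M_i)_i$ is $\|\cdot\|_2$-dense in the unitary group
$\U(M)$. The trace of a word $y$ in these unitaries is a Borel function
of $M$, since $\tau(y)$ is the only scalar in the strongly closed convex
hull of $\{u^M_iy(u^M_i)^*:i\in\N\}$.

A unit vector $\xi$ in a Hilbert $M$-bimodule is \emph{tracial} if
$\langle y\xi,\xi\rangle=\langle\xi y,\xi\rangle=\tau(y)$ for all
$y\in M$. Write $[y,\xi]=y\xi-\xi y$. A $\II_1$ factor has property (T)
if every bimodule with a net of almost central unit vectors has a
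nonzero central vector. Equivalently, for each $\delta>0$ there are a
finite set $S\subseteq M$ and $\varepsilon>0$ such that every tracial
$\xi$ with $\max_{y\in S}\|[y,\xi]\|<\varepsilon$ lies within $\delta$
of a central vector; see \cite{CJ} and \cite[\S4]{Po06a}. Such a factor
does not have property Gamma \cite{CJ}. That is,
\begin{equation}\label{full}
M'\cap M^\omega=\C1,
\end{equation}
where $\omega$ is a fixed free ultrafilter on $\N$.

Let $\F_\infty$ be free on $s_1,s_2,\dots$, and let $Z$ be the compact
space of functions from $\F_\infty$ to the closed unit disc. For
$a\in\U(M)^\N$ and $g\in\F_\infty$, let $g(a)$ be the image of $g$ under
$s_i\mapsto a_i$. The \emph{law} of $a$ is the point $L(a)\in Z$ given
by $L(a)(g)=\tau(g(a))$. We say that $a$ is
\emph{$(n,\varepsilon,\delta)$-Kazhdan} if every tracial vector $\xi$
satisfies
$$
\max_{i\leq n}\|[a_i,\xi]\|<\varepsilon\implies
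\sup_{i\in\N}\|[a_i,\xi]\|\leq\delta .
$$

\begin{lemma}\label{kazhdan}
Let $M$ be a $\II_1$ factor, $\mathcal N\subseteq\U(M)$ a group with
$\mathcal N''=M$, and $a$ a dense sequence in $\mathcal N$.
\begin{enumerate}[\rm(1)]
\item $M$ has property {\rm(T)} if and only if for every $\delta>0$
there are $n$ and $\varepsilon>0$ such that $a$ is
$(n,\varepsilon,\delta)$-Kazhdan.
\item There are Borel sets $Z(n,\varepsilon,\delta)\subseteq Z$, not
depending on $M$ or $a$, such that $a$ is
$(n,\varepsilon,\delta)$-Kazhdan if and only if
$L(a)\in Z(n,\varepsilon,\delta)$.
\end{enumerate}
In particular, the property {\rm(T)} factors form a Borel subset of
$\vN(\mathcal H)$.
\end{lemma}

\begin{proof}
(1) For tracial $\xi$ we have $\|[y,\xi]\|\leq2\|y\|_2$, and the span of
the $a_i$ is $\|\cdot\|_2$-dense in $M$. This gives the forward
implication. Conversely, if $\sup_i\|[a_i,\xi]\|\leq\delta$, then the
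element of least norm in the closed convex hull of
$\{u\xi u^*:u\in\mathcal N\}$ is central and lies within $\delta$ of
$\xi$.

(2) A tracial vector gives a positive definite function
$\psi(g,h)=\langle g(a)\xi h(a)^*,\xi\rangle$ on
$\F_\infty\times\F_\infty$ with
$$
\psi(g,e)=L(a)(g),\qquad\psi(e,h)=\overline{L(a)(h)} .
$$
Every positive definite $\psi$ with these two properties arises in this
way. Indeed, let $(\rho,\xi)$ be its GNS pair. The vectors
$\rho(e,h)\xi$ form a cyclic set for $\rho(\,\cdot\,,e)$, and each has
coefficient function $L(a)$. So $\rho(\,\cdot\,,e)$ extends to a normal
representation of $M$. Likewise $\rho(e,\cdot\,)$ gives a normal right
action.

Now $\|[a_i,\xi]\|^2=2-2\operatorname{Re}\psi(s_i,s_i)$. The normalized
positive definite $\psi$ for which this quantity is less than
$\varepsilon^2$ for all $i\leq n$, and greater than $\delta^2$ for some
$i$, form a $\sigma$-compact set. So do those among them with
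$\psi(e,\cdot\,)=\overline{\psi(\,\cdot\,,e)}$. Let
$Z(n,\varepsilon,\delta)$ be the complement of the image of the latter
set under $\psi\mapsto\psi(\,\cdot\,,e)$.
\end{proof}

The next lemma is the familiar fact that close embeddings of a property
(T) factor are intertwined \cite{Co,Po86}. What matters here is that it
is applied in the ultrapower, where it turns convergence of laws into
convergence up to conjugacy.

\begin{lemma}\label{local}
Let $M,\mathcal N,a$ be as in Lemma \ref{kazhdan}. Assume that $M$ has
property {\rm(T)} and that $a$ is $(n,4r,\frac1{10})$-Kazhdan. Let
$b^m\in\U(M)^\N$ satisfy
$$
L(b^m)\to L(a),\qquad\max_{i\leq n}\|b^m_i-a_i\|_2\leq\tfrac72r .
$$
Then there is a contraction $v\in M^\omega$ with
$\|v-1\|_2\leq\frac1{10}$ and
\begin{equation}\label{intertwine}
(b^m_i)_m\,v=v\,a_i\qquad(i\in\N).
\end{equation}
Every $v\in M^\omega$ satisfying \eqref{intertwine} is a scalar multiple
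of a unitary.
\end{lemma}

\begin{proof}
Since the laws converge, $\theta(a_i)=(b^m_i)_m$ defines a trace
preserving embedding $\theta:M\to M^\omega$. Make $L^2(M^\omega)$ an
$M$-bimodule by $y\cdot\xi\cdot y'=\theta(y)\xi y'$. The vector $1$ is
tracial, so $\|\theta(u)-u\|_2\leq\frac1{10}$ for all $u\in\mathcal N$.
Take for $v$ the element of least $\|\cdot\|_2$-norm in the closed
convex hull of $\{\theta(u)u^*:u\in\mathcal N\}$. By its uniqueness,
$\theta(u)vu^*=v$ for all $u\in\mathcal N$.

If $v$ is any solution of \eqref{intertwine}, then $v^*v$ commutes with
$M$, so it is a scalar by \eqref{full}. As $M^\omega$ is finite, $v$ is
a multiple of a unitary.
\end{proof}

\begin{theorem}\label{upper}
The isomorphism relation for $\II_1$ factors with property {\rm(T)} is
Borel and essentially countable.
\end{theorem}

\begin{proof}
We apply Lemma \ref{count}. Let $Y_M$ be the set of dense sequences in
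$\U(M)$. It is a $G_\delta$ subset of the Polish space $\U(M)^\N$, and
$L:Y_M\to Z$ is continuous. For $j=(n,r)\in\N\times\Q_{>0}$ put
\begin{align*}
d_j(a,b)&=\frac1r\inf_{u\in\U(M)}\max_{i\leq n}\|ua_iu^*-b_i\|_2,\\
R_j&=\{a\in Y_M:a\text{ is }(n,4r,\tfrac1{10})\text{-Kazhdan}\}.
\end{align*}
The set $R_j$ is closed, because $\|[y,\xi]\|\leq2\|y\|_2$ for tracial
$\xi$, and the hypothesis in the Kazhdan condition is a strict
inequality. As a countable dense subset of $Y_M$ we take the sequences
$(u^M_{k_1},\dots,u^M_{k_l},u^M_1,u^M_2,\dots)$.

Condition (A) follows from Lemma \ref{kazhdan}, since the infimum
defining $d_j$ can be taken over the $u^M_i$. The first half of (B) is
clear. If $a\in Y_M$ and $b\in Y_N$ have the same law, then
$a_i\mapsto b_i$ extends to an isomorphism $M\to N$. This is the second
half.

For (C), take any $a\in Y_M$ and choose $j=(n,r)$ so that $a$ is
$(n,6r,\frac1{10})$-Kazhdan. Let $d_j(a,b)\leq\frac12$. Conjugation does
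not affect membership in $R_j$, so we may assume $\|a_i-b_i\|_2<r$ for
$i\leq n$. If $\xi$ is tracial and $\|[b_i,\xi]\|<4r$ for $i\leq n$,
then $\|[a_i,\xi]\|<6r$ for $i\leq n$. Hence
$\|[u,\xi]\|\leq\frac1{10}$ for every $u\in\U(M)$, and $b\in R_j$.

For (D), conjugate each $b^m$ so that
$\max_{i\leq n}\|b^m_i-a_i\|_2\leq\frac72r$. Lemma \ref{local} gives a
unitary $w\in M^\omega$ satisfying \eqref{intertwine}. Represent $w$ by
unitaries $w_m\in M$ and put $\tilde b^m=(w_m^*b^m_iw_m)_i$. Then
$\tilde b^m\to a$ along $\omega$, as required.
\end{proof}

\subsection*{The lower bound}

We use the following form of the Rips construction, due to Ollivier and
Wise \cite[Theorem 1.1 and \S2.1]{OW}; see also \cite{Ol}. \emph{Every
finitely presented group is the quotient of a torsion-free hyperbolic
group of cohomological dimension at most $2$ by an infinite normal
subgroup with property} (T). Write $F=\F_2$. Two applications give exact
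sequences
$$
1\to\Lambda\to G\to F\to1,\qquad1\to K\to\widetilde G\to G\to1,
$$
where $G$ and $\widetilde G$ are as just described, and $\Lambda$ and
$K$ are infinite Kazhdan groups. We form a fibre product, a device used
for property (T) factors by Chifan, Das and Khan \cite{CDK}, and adjoin
the flip $s$ of the two coordinates:
$$
D=(\widetilde G\times_G\widetilde G)\rtimes\langle s\rangle .
$$
The natural map $\pi:D\to G$ has kernel
$\Sigma=(K\times K)\rtimes\langle s\rangle$. Put
$\Gamma=\pi^{-1}(\Lambda)$. Both $\Sigma$ and $\Gamma$ have property
(T), since this property is stable under extensions.

Every nontrivial element of $D$ has infinitely many conjugates under
$K\times K$. For elements $(g_1,g_2)$ this holds because nontrivial
elements of $\widetilde G$ have cyclic centralizers and $K$ is not
virtually cyclic. For the others it follows from
$(k,e)(g_1,g_2)s(k,e)^{-1}=(kg_1,g_2k^{-1})s$.

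For a normalized $2$-cocycle $c:\Lambda\times\Lambda\to\T$, let $M_c$ be
the twisted group von Neumann algebra of $\Gamma$, generated by
unitaries $u_g$ on $\ell^2(\Gamma)$ with
$u_gu_h=c(\pi(g),\pi(h))u_{gh}$. It contains $P=L\Sigma$, and by the
previous paragraph
\begin{equation}\label{irr}
L(K\times K)'\cap M_c=\C1 .
\end{equation}
So $P$ and $M_c$ are $\II_1$ factors. They have property (T), because
$\xi\mapsto u_g\xi u_g^*$ is a unitary representation of the group on
any bimodule.

Fix lifts $\tilde\lambda\in\Gamma$ of the elements $\lambda\in\Lambda$,
with $\tilde e=e$, and put $w_\lambda=u_{\tilde\lambda}$. Then
\begin{equation}\label{cross}
w_\lambda yw_\lambda^*=\alpha_\lambda(y)\quad(y\in P),\qquad
w_\lambda w_\mu=c(\lambda,\mu)\,t_{\lambda,\mu}w_{\lambda\mu},
\end{equation}
where $\alpha_\lambda\in\Aut(P)$ and $t_{\lambda,\mu}\in\U(P)$ do not
depend on $c$. Each $y\in M_c$ has a Fourier expansion
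$y=\sum_\lambda y_\lambda$ with $y_\lambda\in Pw_\lambda$, and the maps
$y\mapsto y_\lambda$ are $P$-bimodular. We note that
\begin{equation}\label{norm}
w\in\U(M_c),\ wPw^*\subseteq P\implies
w\in\U(P)w_\lambda\text{ for some }\lambda\in\Lambda .
\end{equation}
Indeed, any two Fourier components $y,y'$ of $w$ satisfy
$y^*y'\in P'\cap M_c=\C1$. So every nonzero component is a multiple of a
unitary, and by orthogonality there is only one.

We recall Popa's intertwining criterion \cite[\S2]{Po06b}. Let $Q,B$ be
von Neumann subalgebras of a separable tracial algebra $M$, and let
$\mathcal G\subseteq\U(Q)$ be a group generating $Q$. One writes
$Q\prec_MB$ if the following equivalent conditions hold.
\begin{enumerate}[(a)]
\item $Q'\cap\langle M,e_B\rangle$ contains a nonzero projection of
finite trace.
\item No sequence $u_m\in\mathcal G$ satisfies
$\|E_B(yu_my')\|_2\to0$ for all $y,y'\in M$.
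\item There are a projection $p\in M_n(B)$, a normal unital
$*$-homomorphism $\psi:Q\to pM_n(B)p$ and a nonzero partial isometry
$v\in M_{1,n}(M)p$ with $yv=v\psi(y)$ for all $y\in Q$.
\end{enumerate}
For $P\subseteq M_c$, the convergence in (b) says that each Fourier
component of $u_m$ tends to $0$ in $\|\cdot\|_2$.

The next two lemmas adapt known arguments to the present situation;
compare \cite{KV} and \cite[\S8]{IPP}, respectively.

\begin{lemma}\label{embeds}
If $\theta:M_c\to M_{c'}$ is an isomorphism, then
$\theta(P)\prec_{M_{c'}}P$.
\end{lemma}

\begin{proof}
Write $M=M_{c'}$, and let $Q_1,Q_2$ be the images under $\theta$ of the
two copies of $LK$. Define
$$
\Delta:M\to M\,\overline\otimes\,LG,\qquad
\Delta(y)=\sum_\lambda y_\lambda\otimes v_\lambda,
$$
where the $v_g$ are the canonical unitaries of $LG$. This is a trace
preserving embedding. By (b), a subalgebra $Q$ satisfies $Q\prec_MP$ if
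and only if $\Delta(Q)\prec M\otimes1$.

Suppose $\Delta(Q_1)\not\prec M\otimes1$. By \cite[Corollary F.14]{BO}
there is an abelian subalgebra $A\subseteq\Delta(Q_1)$ with
$A\not\prec M\otimes1$. Since $G$ is hyperbolic, the theorem of Popa and
Vaes \cite[Theorem 1.4]{PV} says that the normalizer of such an $A$
generates an algebra which is amenable relative to $M\otimes1$. That
algebra contains $\Delta(Q_2)$. So the bimodule
$L^2\langle M\,\overline\otimes\,LG,e_{M\otimes1}\rangle$ has a net of
almost $\Delta(Q_2)$-central unit vectors \cite[Theorem 2.1]{OP}. By
property (T) it has a nonzero $\Delta(Q_2)$-central vector, and spectral
calculus gives (a). We conclude that $Q_1\prec_MP$ or $Q_2\prec_MP$.
These algebras are conjugate by $\theta(u_s)$, so both relations hold.

For finite $S\subseteq\Lambda$, let
$p_S=\sum_{\lambda\in S}w_\lambda e_Pw_\lambda^*$, so that
$p_S(y)=\sum_{\lambda\in S}y_\lambda$ on $L^2(M)$. Call a set of
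unitaries \emph{tight} if $\|u-p_S(u)\|_2\to0$ uniformly on it as $S$
increases to $\Lambda$. We claim that $\U(Q_i)$ is tight.

Let $z\neq0$ be the supremum of the finite trace projections in
$Q_i'\cap\langle M,e_P\rangle$, and let $J$ be the canonical conjugation
on $L^2(M)$. Conjugation by $Jw_\lambda J$ preserves this algebra and
its trace, and hence fixes $z$. Since $z$ also commutes with $JPJ$, we
get $z\in M$. Conjugation by unitaries of $Q_1$ and $Q_2$ fixes $z$ as
well, so $z=1$ by \eqref{irr}. Given $\varepsilon>0$, we can therefore
choose a finite trace projection $f\in Q_i'\cap\langle M,e_P\rangle$
with $\|(1-f)\hat1\|<\varepsilon$. For $T\in\langle M,e_P\rangle$ and
$u\in\U(M)$ we have
$\|T\hat u\|^2=\Tr(e_Pu^*T^*Tue_P)\leq\Tr(T^*T)$. Hence for
$u\in\U(Q_i)$,
$$
\|(1-p_S)\hat u\|\leq\|(1-p_S)f\hat u\|+\|u(1-f)\hat1\|
\leq\Tr(f(1-p_S)f)^{1/2}+\varepsilon .
$$
The first term on the right tends to $0$, which proves the claim.

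A product of two tight sets is tight. Indeed, $p_S(u)p_{S'}(u')$ has
Fourier support in $SS'$, and
$$
\|uu'-p_S(u)p_{S'}(u')\|_2\leq\|u-p_S(u)\|_2+|S|\,\|u'-p_{S'}(u')\|_2 .
$$
So the group $\U(Q_1)\U(Q_2)\{1,\theta(u_s)\}$ is tight. It generates
$\theta(P)$, and (b) follows.
\end{proof}

\begin{lemma}\label{conj}
If $\theta:M_c\to M_{c'}$ is an isomorphism, then $u\theta(P)u^*=P$ for
some unitary $u\in M_{c'}$.
\end{lemma}

\begin{proof}
Write $M=M_{c'}$ and $Q=\theta(P)$. By Lemma \ref{embeds} there are
$p,\psi,v$ as in (c). Put
$$
\mathcal A=\psi(Q)'\cap pM_n(M)p,\qquad
\mathcal A_0=\psi(Q)'\cap pM_n(P)p .
$$
Since $Q'\cap M=\C1$, we have $vv^*=1$, and $v^*v$ is a minimal
projection of $\mathcal A$. If $z$ is its central support, then
$z\mathcal A$ is a matrix algebra. So $\mathcal A_0$ has a minimal
projection $p_0$ with $p_0z\neq0$, and $v^*v$ is equivalent in
$\mathcal A$ to a subprojection of $p_0$. Replacing $p$ by $p_0$ and
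adjusting $\psi$ and $v$, we may assume that $\mathcal A_0=\C p$.

If $y\in\mathcal A$, then each Fourier component $y_\lambda$ lies in
$\mathcal A$, and $y_\lambda^*y_\lambda\in\mathcal A_0$. So a nonzero
$y_\lambda$ is a multiple of a unitary of $\mathcal A$. If
$\lambda\neq e$, all nonzero powers of this unitary have trace zero,
because $\Lambda$ is torsion-free. Then $\mathcal A$ would be diffuse,
which it is not. Hence $\mathcal A=\C p$ and $v^*v=p$. In particular $p$
has trace $1$ in the normalization where $1_P$ does, so there is
$v_0\in M_{1,n}(P)$ with $v_0^*v_0=p$ and $v_0v_0^*=1$. The unitary
$u=v_0v^*$ satisfies $uQu^*\subseteq P$.

Replace $\theta$ by $\Ad u\circ\theta$, so that
$P\subseteq\theta^{-1}(P)$. The same argument for $\theta^{-1}$ gives a
unitary $w\in M_c$ with
$wPw^*\subseteq w\theta^{-1}(P)w^*\subseteq P$. By \eqref{norm} we have
$wPw^*=P$, and so $\theta^{-1}(P)=P$.
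\end{proof}

\begin{lemma}\label{cocycles}
There is a countable set $\mathcal B\subseteq H^2(\Lambda,\T)$ such that
whenever $M_c\simeq M_{c'}$, we have $[c]=b\cdot\delta^*[c']$ for some
$b\in\mathcal B$ and $\delta\in\Aut(\Lambda)$.
\end{lemma}

\begin{proof}
The group $\Out(P)$ is countable \cite{Co}; fix a set of
representatives. Let $\theta:M_c\to M_{c'}$ be an isomorphism. By Lemma
\ref{conj} we may assume that $\theta(P)=P$ and that $\beta=\theta|_P$
is one of the representatives. By \eqref{norm},
$\theta(w_\lambda)=v_\lambda w_{\delta(\lambda)}$ with
$v_\lambda\in\U(P)$ and $\delta\in\Aut(\Lambda)$. Then
$\beta\alpha_\lambda\beta^{-1}=\Ad v_\lambda\circ\alpha_{\delta(\lambda)}$,
so the pair $(\beta,\delta)$ determines each $v_\lambda$ up to a scalar.
Applying $\theta$ to \eqref{cross} gives
$$
c(\lambda,\mu)\,\overline{c'(\delta(\lambda),\delta(\mu))}\,1
=v_\lambda\,\alpha_{\delta(\lambda)}(v_\mu)\,
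t_{\delta(\lambda),\delta(\mu)}\,v_{\lambda\mu}^*\,
\beta(t_{\lambda,\mu})^* .
$$
Up to a coboundary, the right side depends only on $(\beta,\delta)$.
There are countably many such pairs, as $\Lambda$ is finitely generated.
\end{proof}

We now need a supply of cocycles on $\Lambda$. Conjugation in $G$ makes
$H_2(\Lambda;\Z)$ a $\Z[F]$-module.

\begin{lemma}\label{homology}
There are a $\Z[F]$-linear map $\kappa:H_2(\Lambda;\Z)\to\Z[F]$ and a
class $\sigma\in H_2(\Lambda;\Z)$ such that the coefficients of
$\kappa(\sigma)$ have nonzero sum.
\end{lemma}

\begin{proof}
The group $G$ has an infinite finitely generated normal subgroup of
infinite index, so its first $\ell^2$-Betti number vanishes
\cite[Th\'eor\`eme 6.8]{Ga}. It has a finite classifying space and
cohomological dimension at most $2$. Hence
$$
1-b_1(G)+b_2(G)=\chi(G)=b_2^{(2)}(G)\geq0 .
$$
By property (T), $H_1(\Lambda;\Q)=0$. Since $F$ is free, the
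Hochschild-Serre spectral sequence shows that $b_1(G)=2$ and that
$H_2(\Lambda;\Q)\to H_2(G;\Q)$ is onto. So $b_2(G)\geq1$, and some
$\sigma\in H_2(\Lambda;\Z)$ has nonzero image in $H_2(G;\Z)$.

Take a resolution $0\to C_2\to C_1\to C_0\to\Z$ by finitely generated
projective $\Z[G]$-modules, and write $C_2$ as a direct summand of
$\Z[G]^r$. Passing to coinvariants gives
$$
H_2(\Lambda;\Z)\subseteq(C_2)_\Lambda\subseteq\Z[F]^r,\qquad
H_2(G;\Z)\subseteq(C_2)_G\subseteq\Z^r .
$$
The map $H_2(\Lambda;\Z)\to H_2(G;\Z)$ sums the coefficients in each
coordinate. Let $\kappa$ be a coordinate in which the image of $\sigma$
is nonzero.
\end{proof}

\begin{theorem}\label{lower}
There is a Borel family of cocycles $(c_x)_{x\in2^F}$ such that
$M_{c_x}\simeq M_{c_y}$ if and only if $x$ and $y$ lie in the same orbit
of the shift action of $F$.
\end{theorem}

\begin{proof}
Since $\T$ is divisible, the pairing $\langle\cdot,\cdot\rangle$
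identifies $H^2(\Lambda,\T)$ with the character group of
$H_2(\Lambda;\Z)$. Let $V\subseteq\R$ be the countable $\Q$-vector space
spanned by $1$ and all $t$ such that
$e^{2\pi it}=\langle b,\sigma\rangle$ for some $b\in\mathcal B$. For
each $n$, the $n$-tuples of reals that are linearly dependent over $\Q$
modulo $V$ form a meagre set. So Mycielski's theorem \cite[19.1]{Ke}
gives a continuous injection $z:2^F\to\R$ whose range is linearly
independent over $\Q$ modulo $V$. Define additive maps
$$
z_x:\Z[F]\to\R,\qquad z_x(f)=z(f^{-1}x)\quad(f\in F).
$$

In the normalized bar complex of $\Lambda$, the $2$-cycles form a direct
summand of the $2$-chains, because the quotient is free abelian. So
$\kappa$ is represented by a normalized $2$-cocycle
$\tilde\kappa:\Lambda\times\Lambda\to\Z[F]$, where $\Lambda$ acts
trivially on the coefficients. Put
$$
c_x(\lambda,\mu)=\exp\bigl(2\pi i\,z_x(\tilde\kappa(\lambda,\mu))\bigr).
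$$
Then $\langle c_x,\sigma'\rangle=\exp(2\pi i\,z_x(\kappa(\sigma')))$ for
every $\sigma'\in H_2(\Lambda;\Z)$.

Let $f\in F$, choose $g\in G$ above $f$, and let
$\gamma=\Ad g|_\Lambda$. Since $\kappa$ is $\Z[F]$-linear and
$z_x(f\,\cdot)=z_{f^{-1}x}$, we get $\gamma^*[c_x]=[c_{f^{-1}x}]$. The
automorphism $\gamma$ lifts to $\Gamma$, by conjugation with an element
of $D$ above $g$. Hence $M_{c_x}\simeq M_{c_{f^{-1}x}}$.

Conversely, suppose $M_{c_x}\simeq M_{c_y}$. By Lemma \ref{cocycles}
there is $\delta\in\Aut(\Lambda)$ with
$$
z_x(\kappa(\sigma))-z_y(\kappa(\delta_*\sigma))\in V .
$$
The first term is an integer combination of the numbers $z(x')$ with
$x'\in Fx$. Its coefficients have nonzero sum, so at least one of them
is nonzero even after equal points $x'$ are collected. The second term
is an integer combination of the $z(y')$ with $y'\in Fy$. By the choice
of $z$, the orbits $Fx$ and $Fy$ must meet.
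\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The generators $u_g\in\U(\ell^2(\Gamma))$ of $M_{c_x}$ depend
continuously on $x$, so $x\mapsto M_{c_x}$ is a Borel map into
$\vN(\ell^2(\Gamma))$ by \cite{Ef}. By Theorem \ref{lower}, it reduces
$E_\infty$ to isomorphism of property (T) factors. Theorem \ref{upper}
and the universality of $E_\infty$ give a reduction in the other
direction. The statement about finitely generated groups follows from
\cite{TV}.
\end{proof}

\begin{remarks}
1. The proof of Theorem \ref{upper} can be carried out inside the
normalizer of a Cartan subalgebra, as follows.

\begin{proof}[Proof of Theorem \ref{oe}]
For a free ergodic action $x$ of $H$ on a fixed standard non-atomic
probability space, let $A\subseteq M$ be the associated Cartan
inclusion, $\mathcal R$ the orbit relation, and $\mathcal N$ the
normalizer of $A$ in $M$. Let $Y_x$ be the Polish space of dense
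sequences $a$ in $\mathcal N$ for which $(a_{2i})_i$ is a dense sequence
in $\U(A)$. Define $L,d_j,R_j$ as before, with the infimum in $d_j$
taken over $\mathcal N$.

For $g\in H$ and $B$ in a fixed countable dense subalgebra of the
measure algebra, consider the involution that exchanges $B\setminus gB$
with its image under $g$. These involutions generate a dense subgroup of
the full group of $\mathcal R$. So the words in the corresponding
unitaries and in a fixed dense sequence of $\U(A)$ are dense in
$\mathcal N$, and their moments are Borel functions of $x$. With Lemma
\ref{kazhdan}, this shows that our set of actions is Borel and that (A)
holds. Condition (B) holds because two actions are orbit equivalent
exactly when their Cartan inclusions are isomorphic \cite{FM}. The proof
of (C) is unchanged.

For (D), we must show that the unitary in \eqref{intertwine} can be
represented by elements of $\mathcal N$. Represent the element $v$ of
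Lemma \ref{local} by contractions $v_m$, viewed as functions on
$\mathcal R$ through $L^2(M)=L^2(\mathcal R)$. Put
$h(\zeta)=\zeta\,\eta(|\zeta|)$ for $\zeta\in\C$, where $\eta$ is $0$ on
$[0,\frac34]$, is $1$ on $[\frac45,\infty)$, and is affine in between.
Let $v'_m=h\circ v_m$.

Almost every row and column of $|v_m|^2$ has sum at most $1$, so $v'_m$
is supported on the graph of a partial bijection. Extending that
bijection to an element of the full group, we can write $v'_m=y_mw_m$
with $y_m\in A$, $0\leq y_m\leq1$ and $w_m\in\mathcal N$. Left and right
multiplication by elements of $\mathcal N$ permute the points of
$\mathcal R$ and multiply by phases, so they commute with applying $h$.
As $h$ is Lipschitz, $v'=(v'_m)$ again satisfies \eqref{intertwine}.
Since $\|v-1\|_2\leq\frac1{10}$, for $\omega$-most $m$ we have
$|v_m|\geq\frac45$ on at least half of the diagonal. So $v'\neq0$, and
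by Lemma \ref{local} it is a nonzero multiple of a unitary. Therefore
$(y_m)$ is a nonzero scalar, and $(w_m)$ satisfies \eqref{intertwine}.
Lemma \ref{count} now applies.
\end{proof}

2. Sasyk and T\"ornquist \cite{ST10} construct a family of $\ITPFI_2$
factors, indexed by $c_0$, on which isomorphism has meagre classes and
is generically $S_\infty$-ergodic. By Theorem \ref{upper}, every Borel
assignment of property (T) factors to that family which respects
isomorphism is constant, up to isomorphism, on a comeagre set.

\medskip

3. The group $\Gamma_M$ of Theorem \ref{main} is obtained by coding the
countable set $\mathcal C_M$. We make no claim that it is algebraically
related to $M$. The lower bound makes essential use of cocycles, and we
leave open whether $E_\infty$ also reduces to isomorphism of the
untwisted factors of icc Kazhdan groups.
\end{remarks}

\end{document}
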